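\documentclass[11pt]{article}
\usepackage[small]{titlesec}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\ov{\partial}}
\newcommand{\dd}[2]{\sqrt{-1}\,\partial #1\wedge\ov{\partial} #2}
\newcommand{\oeuc}{\omega_{\mathrm{Eucl}}}
\newcommand{\ofs}{\omega_{\mathrm{FS}}}

\begin{document}

\centerline{\bf \Large Hartogs extension and K\"ahler metrics of nonpositive Ricci curvature}

\bigskip
\bigskip
\noindent
\begin{center}
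Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract} \ We prove a Hartogs extension theorem for maps into complete K\"ahler manifolds of nonpositive Ricci curvature, with no lower bound on the curvature or the injectivity radius. When the target is a surface, every meromorphic map extends to the envelope of holomorphy. In particular, a domain in $\C^2$ is a domain of holomorphy if and only if it carries a complete K\"ahler metric with $\Ric\le 0$. This removes from a theorem of Mok and Yau both the boundedness of the domain and the lower Ricci bound. We show that neither hypothesis can be removed in any dimension $n\ge 3$.

\section{Introduction}

In 1956, Grauert \cite{Gra} proved that every domain of holomorphy in $\C^n$ carries a complete K\"ahler metric. He showed that the converse holds when the boundary is real analytic. It fails in general, since a ball with its center removed also carries such a metric. Ohsawa \cite{O} and Diederich-Pflug \cite{DP} later weakened the assumption on the boundary. To dispense with it altogether, one needs a condition on the curvature.

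Two such conditions are classical. Griffiths \cite{Gri} and Shiffman \cite{Sh} proved that Hartogs' extension theorem holds for holomorphic maps into a complete Hermitian manifold of nonpositive \emph{holomorphic sectional} curvature. A domain with such a metric is therefore a domain of holomorphy. For the \emph{Ricci} curvature, Mok-Yau \cite{MY}, building on Cheng-Yau \cite{CY}, showed that every bounded domain of holomorphy has a complete K\"ahler-Einstein metric. Conversely, they showed that a bounded domain with a complete K\"ahler metric satisfying
\begin{equation}\label{my}
-C\omega\le \Ric(\omega)\le 0
\end{equation}
is a domain of holomorphy (see also \cite{P}).

This leaves two questions. Is a domain with a complete K\"ahler metric of nonpositive Ricci curvature always a domain of holomorphy? More generally, is there an extension theorem of Griffiths-Shiffman type for the Ricci curvature? To our knowledge both have remained open, even for surfaces, and we answer them here. Meromorphic extension is known for compact K\"ahler targets, and more generally for disc-convex ones, by the work of Siu \cite{Si} and Ivashkovich \cite{I1}; see \cite{I4} for a survey of the equidimensional case. The issue is thus to prevent the image from escaping to infinity.

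The extra hypotheses in \cite{MY} have a clear role. On a bounded domain, the lower bound in (\ref{my}) and the Schwarz lemma \cite{Y} give $\omega\ge c\,\oeuc$, so that an upper bound for the volume form bounds the metric. Without them, the metric may be very long in one direction and very short in another.

We first explain informally how this is overcome when the target $M$ is a surface. Consider a one-parameter family of holomorphic discs in $M$ whose boundaries stay in a compact set. Their areas are bounded by Stokes' theorem, but a disc of bounded area may still send a long thin finger far out into $M$. Song and Weinkove faced a similar problem in showing that a curve whose area tends to zero along the K\"ahler-Ricci flow also shrinks in diameter. Their solution \cite[Lemma 3.2]{SW} pairs a length-area estimate \emph{along} the curve with a bound for the metric \emph{transverse} to it, obtained from an upper bound on the volume form.

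Our argument has a similar pairing, with the part of a disc lying beyond distance $R$ in place of the contracted curve. Let $a(R)$ be the area of this part in $M$, and $e(R)$ its Euclidean area in the source, each maximized over the family. A length-area estimate gives $e(R+1)\le Ca(R)^2$. The pointwise maximum principle estimates of \cite{SW} are not available for the transverse direction. Instead we use the fact that, when the volume form is bounded, a disc must move slowly wherever it is stretched. This gives $a(R+1)\le C\sqrt{a(R)e(R)}$. Together, these inequalities at all scales force $a(R)$ to vanish for a finite $R$.

To state the general result, write $\Delta_r\subset\C$ for the disc of radius $r$, and put $\Delta=\Delta_1$ and $A^m_r=\Delta^m\setminus\ov{\Delta_r^m}$. For $p,m\ge1$, a \emph{Hartogs figure} is a set
\begin{equation}
H^{p,m}=(\Delta^p\times A^m_r)\cup(\Delta_\ve^p\times\Delta^m),\qquad 0<r,\ve<1.
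\end{equation}
We use the following curvature condition, studied by Ni \cite{N}.

\begin{definition}
A K\"ahler manifold $(M,\omega)$ with curvature tensor $\mathrm{Rm}$ has $\Ric_k\le0$ if
$$\sum_{i=1}^k \mathrm{Rm}(v,\ov v,e_i,\ov{e_i})\le 0$$
for all orthonormal $e_1,\dots,e_k\in T^{1,0}_xM$, all $v$ in their span, and all $x\in M$.
\end{definition}

For $k=1$ this says that the holomorphic sectional curvature is nonpositive. For $k=\dim M$ it says that $\Ric(\omega)\le0$. The main theorem of the paper is the following.

\begin{theorem}\label{thmmain}
Let $(M,\omega)$ be a complete K\"ahler manifold with $\Ric_{m+1}\le0$, where $m\ge1$. Then every holomorphic map $f:H^{p,m}\to M$ extends to a meromorphic map from $\Delta^{p+m}$ to $M$. In particular this holds with $m=n-1$ whenever $\dim M=n\ge2$ and $\Ric(\omega)\le0$.
\end{theorem}

\begin{example}
Suppose that $\dim M=n\ge 2$ and $\Ric(\omega)\le 0$, and let $K\subset\Delta^n$ be compact with connected complement. After an automorphism of $\Delta^n$, this complement contains a figure $H^{1,n-1}$. Hence every holomorphic map $\Delta^n\setminus K\to M$ extends meromorphically across $K$. The extension need not be holomorphic, as one sees from the double cover $\C^2\setminus\{0\}\to T^*\mathbb P^1\setminus \mathbb{P}^1$ and the Eguchi-Hanson metric on $T^*\mathbb P^1$.
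\end{example}

For surfaces, Theorem \ref{thmmain} leads to the strongest form of the Hartogs phenomenon.

\begin{theorem}\label{thmsurf}
\begin{enumerate}
\item[(i)] Let $M$ be a complete K\"ahler surface with $\Ric\le0$, or more generally a complete K\"ahler manifold with $\Ric_2\le0$. Let $D$ be a domain in a Stein manifold of any dimension. Then every meromorphic map from $D$ to $M$ extends meromorphically to the envelope of holomorphy of $D$.
\item[(ii)] A domain in $\C^2$, or an unramified domain over any Stein surface, is Stein if and only if it admits a complete K\"ahler metric with $\Ric\le0$.
\item[(iii)] If a domain in an arbitrary complex surface admits a complete K\"ahler metric with $\Ric\le 0$, then it is locally Stein.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) apply in particular to complete Ricci-flat metrics, with no assumption on their geometry at infinity. In higher dimensions the first question has the opposite answer.

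\begin{theorem}\label{thmex}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] There is a non-pseudoconvex domain in $\C^n$, necessarily unbounded, with a complete K\"ahler-Einstein metric satisfying $\Ric(\omega)=-\omega$.
\item[(ii)] There is a bounded non-pseudoconvex domain in $\C^n$ with a complete K\"ahler metric satisfying $\Ric(\omega)\le0$.
\end{enumerate}
If $M$ is either of these domains, the conclusion of Theorem \ref{thmmain} fails for all $1\le m\le n-2$.
\end{theorem}

Thus $m=n-1$ is optimal under the hypothesis $\Ric(\omega)\le0$. We do not know whether a domain in $\C^n$, $n\ge3$, with a complete Ricci-flat K\"ahler metric must be pseudoconvex.

On compact K\"ahler manifolds, diameter bounds in terms of the volume form were obtained by Li \cite{L}, Guo-Phong-Song-Sturm \cite{GPSS} and Vu \cite{V}, among others. These rely on global pluripotential theory. Our situation differs in that the map is known only on one side of the slice we wish to cross, and we solve no Monge-Amp\`ere equation. The repeated integration by parts in Lemma \ref{lemmaLA} is in the spirit of the Chern-Levine-Nirenberg inequalities and of the complex Sobolev spaces of Dinh-Sibony \cite{DS}, which are used in \cite{V}. Once the image is bounded, the extension is supplied by Ivashkovich's continuity principle \cite{I2,I3}.

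The paper is arranged as follows. Section \ref{sectkey} contains the estimates along and across the slices, and Section \ref{sectdiam} combines them to bound the image. Theorem \ref{thmmain} is proved in Section \ref{sectcont}, Theorem \ref{thmsurf} in Section \ref{sectsurf}, and Theorem \ref{thmex} in Section \ref{sectex}.

Manifolds are assumed connected. Meromorphic maps are understood in the sense of Remmert, so the graph is proper over the source and the indeterminacy set is analytic of codimension at least two. Constants denoted by $C$ may change from one occurrence to the next.

\section{Key estimates}\label{sectkey}

Let $(M,\omega)$ be as in Theorem \ref{thmmain}. Fix $r\in(0,1)$, $\Lambda\ge1$ and a compact set $K\subset M$, and write $A=A^m_r$. We use coordinates $(c,\zeta)\in\C\times\C^m$, and put
$$\beta=\ddbar|\zeta|^2,\qquad \oeuc=\sqrt{-1}\,dc\wedge d\ov c+\beta.$$

Let $U=\Delta_t$ with $0<t\le1$. In this section and the next, $f$ is a meromorphic map from $U\times\Delta^m$ to $M$ which is holomorphic near the set $S=(U\times A)\cup(\{0\}\times\Delta^m)$ and satisfies
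\begin{equation}\label{hyp}
f(S)\subset K,\qquad f^*\omega\le\Lambda\,\oeuc\quad\textrm{at all points of }S.
\end{equation}
A constant is called \emph{uniform} if it depends only on $m$, $r$ and $\Lambda$.

Since $M$ is complete, smoothing a small multiple of the distance from a point and subtracting a constant gives a smooth function $\rho$ on $M$ with compact sublevel sets such that
\begin{equation}\label{rho}
\rho\le0\ \textrm{ on }K,\qquad \dd{\rho}{\rho}\le\omega.
\end{equation}
Our aim is to bound $\rho\circ f$ from above.

The indeterminacy set $I$ of $f$ lies in $U\times\ov{\Delta^m_r}$. It meets each slice $\{c\}\times\Delta^m$ in a compact analytic subset of the polydisc, that is, in a finite set $I_c$. Away from $I$, let $g$ be the matrix of $f^*\omega$ in the coordinates $(c,\zeta)$, and let $g'$ be its $m\times m$ block in the $\zeta$ variables. The curvature assumption is used only in the following bound for the volume form.

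\begin{lemma}\label{lemmadet}
On $(U\times\Delta^m)\setminus I$ we have $\det g\le\Lambda^{m+1}$.
\end{lemma}

\begin{proof}
We may assume that $\det g\not\equiv0$. Where $\det g>0$ the map $f$ is an immersion, and the Gauss equation together with $\Ric_{m+1}\le0$ gives $\Ric(f^*\omega)\le0$. So $\log\det g$ is plurisubharmonic there. It tends to $-\infty$ at the zeros of $\det g$, and hence is plurisubharmonic on the whole complement of $I$. As $I$ has codimension at least two, it extends plurisubharmonically across $I$ \cite{GR}. The lemma follows from (\ref{hyp}) and the maximum principle on each slice.
\end{proof}

In order to integrate by parts, we resolve the singularities of the graph of $f$. This gives a manifold $Z$ and a proper modification $\sigma:Z\to U\times\Delta^m$, biholomorphic outside $E=\sigma^{-1}(I)$, such that $F=f\circ\sigma$ is holomorphic. Put $\Theta=F^*\omega$. We write $\rho$, $\zeta$ and $\beta$ also for their pullbacks to $Z$. The forms $\Theta$ and $\beta$ are smooth, closed and semipositive, and $\dd{\rho}{\rho}\le\Theta$.

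Let $q:Z\to U$ be the projection and let $Z_c=q^{-1}(c)$. The critical points of $q$ lie in $E$, which is proper over $U$. By the theorems of Remmert and Sard there is a discrete set $\Sigma\subset U\setminus\{0\}$ such that every $c\notin\Sigma$ is a regular value of $q$ with $E\cap Z_c$ nowhere dense in $Z_c$. We call $c\in U$ \emph{admissible} if the segment $[0,c]$ misses $\Sigma$. The admissible points are dense in $U$. For such $c\neq 0$, the set $Y_c=q^{-1}([0,c])$ is a smooth real hypersurface with boundary $Z_c-Z_0$.

\begin{lemma}\label{lemmavol}
There is a uniform constant $V$ such that $\int_{Z_c}(\Theta+\beta)^m\le V$ for all admissible $c$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi(\zeta)$ with values in $[0,1]$ and compact support in $\Delta^m$, equal to $1$ near $\ov{\Delta^m_r}$. By Stokes' theorem,
$$\int_{Z_c}\chi\,(\Theta+\beta)^m=\int_{Z_0}\chi\,(\Theta+\beta)^m+\int_{Y_c}d\chi\wedge(\Theta+\beta)^m.$$
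Both integrands on the right are supported over $S$, and so is $(1-\chi)(\Theta+\beta)^m$ on $Z_c$. All three are uniformly bounded by (\ref{hyp}).
\end{proof}

For $R\ge0$ and admissible $c$, we measure the far part of the slice in two ways:
\begin{equation}
a_c(R)=\int_{Z_c\cap\{\rho>R\}}\Theta^m,\qquad e_c(R)=\int_{Z_c\cap\{\rho>R\}}\beta^m.
\end{equation}
Given $\delta>0$, choose a smooth function $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,R]$, $\eta=1$ on $[R+\delta,\infty)$ and $0\le\eta'\le2/\delta$. Set $w=\eta(\rho)$. By (\ref{hyp}) and (\ref{rho}), $w$ vanishes over $S$. In particular it vanishes on $Z_0$, and has compact support in $Z_c$ and in $Y_c$.

We begin with the length-area estimate along a slice.

\begin{lemma}\label{lemmaLA}
There is a uniform $C$ such that for all admissible $c$, all $R\ge0$ and all $\delta>0$,
\begin{equation}
e_c(R+\delta)\le C\,\delta^{-2(m+1)}\,a_c(R)^{1+1/m}.
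\end{equation}
\end{lemma}

\begin{proof}
We work on $Z_c$. There $dw$ vanishes outside $\{\rho>R\}$, and $\dd{w}{w}\le4\delta^{-2}\Theta$. Define
$$J_0=a_c(R),\qquad J_k=\int_{Z_c}w^{2k}\,\beta^k\wedge\Theta^{m-k}\quad(1\le k\le m).$$
Writing $T_k=\beta^{k-1}\wedge\Theta^{m-k}$, we have for $1\le k\le m$,
\begin{equation}\label{grad}
\int_{Z_c}w^{2k-2}\,\dd{w}{w}\wedge T_k\le4\delta^{-2}J_{k-1}.
\end{equation}
The function $\psi=|\zeta|^2$ satisfies $\ddbar\psi=\beta$ and $\dd{\psi}{\psi}\le m\beta$. The form $T_k$ is closed and positive. Integrating by parts, and applying the Cauchy-Schwarz inequality and (\ref{grad}), we obtain
$$J_k=-2k\int_{Z_c}w^{2k-1}\,\dd{w}{\psi}\wedge T_k\le2k\left(4\delta^{-2}J_{k-1}\right)^{1/2}(mJ_k)^{1/2}.$$
Thus $J_k\le16mk^2\delta^{-2}J_{k-1}$, and so $J_{m-1}\le C\delta^{-2(m-1)}a_c(R)$.

Now regard $w$ as a function on $\Delta^m\setminus I_c$. From (\ref{grad}) with $k=m$,
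\begin{equation}
\int_{\Delta^m\setminus I_c}|\nabla(w^m)|^2\beta^m\le C\delta^{-2m}a_c(R),
\end{equation}
where the gradient is Euclidean. The function $w^m$ is bounded and vanishes on $A$, and the finite set $I_c$ has zero capacity. Hence $w^m\in W^{1,2}_0(\Delta^m)$. The exponent $2+2/m$ is below the critical Sobolev exponent in real dimension $2m$, so
$$e_c(R+\delta)\le\int_{\Delta^m}(w^m)^{2+2/m}\beta^m\le C\left(\delta^{-2m}a_c(R)\right)^{1+1/m},$$
as required.
\end{proof}

The next lemma is the transverse estimate. It limits the rate at which volume can enter the far part of a slice as the parameter varies.

\begin{lemma}\label{lemmatrans}
There is a uniform $C$ such that for all admissible $c$, all $R\ge0$ and all $\delta>0$,
\begin{equation}
a_c(R+\delta)\le\frac C\delta\,\sup_{s\in[0,c]}\sqrt{a_s(R)\,e_s(R)}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $c\ne0$. Let $\ell$ be the arclength along $[0,c]$. We claim that on $Y_c\setminus E$,
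\begin{equation}\label{claim}
|d\rho\wedge\Theta^m|\le2\sqrt{\det g\,\det g'}\ |d\ell\wedge\beta^m|.
\end{equation}
This is a pointwise statement which uses only $\dd{\rho}{\rho}\le\Theta$. Replacing $\Theta$ by $\Theta+\ve\oeuc$ and letting $\ve\to0$, we may therefore assume that $\Theta$ is positive definite at the point in question.

Let $v$ be the $(1,0)$ vector which is $\Theta$-orthogonal to the slice and projects to the complex number $c/|c|$ in the base. Then
$$|v|^2_\Theta=\frac{\det g}{\det g'}.$$
The real vector $X=v+\ov v$ is tangent to $Y_c$ and satisfies $d\ell(X)=1$. The form $\iota_X\Theta$ vanishes on the slice. Hence the restriction of $\iota_X(d\rho\wedge\Theta^m)$ to the slice is
$$X(\rho)\,\Theta^m=X(\rho)\,(\det g')\,\beta^m.$$
Since $|X(\rho)|\le2|v(\rho)|\le2|v|_\Theta$, this proves (\ref{claim}).

The set $E\cap Y_c$ has measure zero in $Y_c$, and $w=0$ on $Z_0$. By Stokes' theorem, (\ref{claim}) and Lemma \ref{lemmadet},
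\begin{align*}
a_c(R+\delta)&\le\int_{Z_c}w\,\Theta^m=\int_{Y_c}\eta'(\rho)\,d\rho\wedge\Theta^m\\
&\le\frac{4\Lambda^{(m+1)/2}}{\delta}\int_{s\in[0,c]}\left(\int_{Z_s\cap\{\rho>R\}}\sqrt{\det g'}\,\beta^m\right)d\ell.
\end{align*}
By the Cauchy-Schwarz inequality, the inner integral is at most $\sqrt{a_s(R)e_s(R)}$. The segment has length at most $1$, and the lemma follows.
\end{proof}

\section{The diameter bound}\label{sectdiam}

We now combine the two estimates by an iteration of De Giorgi type. Since no slice is contained in $I$, the restriction $f_c=f(c,\cdot)$ is a meromorphic map from $\Delta^m$ to $M$ for every $c\in U$.

\begin{proposition}\label{propdiam}
There are uniform constants $R_*$ and $V$ such that, for every $c\in U$, the image of $f_c$ lies in the compact set $\{\rho\le R_*\}$, and the graph of $f_c$ has volume at most $V$ with respect to $\beta+\omega$.
\end{proposition}

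\begin{proof}
Let $a(R)$ and $e(R)$ be the suprema of $a_c(R)$ and $e_c(R)$ over all admissible $c$. These are nonincreasing in $R$, and $a(0)\le V$ by Lemma \ref{lemmavol}. If $c$ is admissible then so is every point of $[0,c]$. Lemmas \ref{lemmatrans} and \ref{lemmaLA} therefore give, for $R\ge0$ and $\delta>0$,
\begin{equation}\label{iter}
a(R+2\delta)\le\frac C\delta\sqrt{a(R+\delta)\,e(R+\delta)}\le C_0\,\delta^{-(m+2)}\,a(R)^{1+\frac1{2m}},
\end{equation}
with $C_0$ uniform. Put $\mu=2m(m+2)$ and choose a uniform $\delta_0$ so large that
$$C_0\,\delta_0^{-(m+2)}\,V^{\frac1{2m}}\le2^{-\mu}.$$
Define $R_0=0$ and $R_{j+1}=R_j+2^{1-j}\delta_0$. We claim that $a(R_j)\le2^{-j\mu}V$ for all $j$. This holds for $j=0$. If it holds for $j$, then (\ref{iter}) with $\delta=2^{-j}\delta_0$ gives
$$a(R_{j+1})\le C_0\,\delta_0^{-(m+2)}\,2^{j(m+2)}\left(2^{-j\mu}V\right)^{\frac1{2m}}2^{-j\mu}V\le2^{-(j+1)\mu}V.$$

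Since $R_j\le4\delta_0$, we conclude that $a(4\delta_0)=0$. By Lemma \ref{lemmaLA}, $e(R_*)=0$ for $R_*=4\delta_0+1$. So for admissible $c$, the open subset $\{\rho\circ f_c>R_*\}$ of $\Delta^m\setminus I_c$ has measure zero, and is empty. The admissible points are dense, so $\rho\circ f\le R_*$ outside $I$, and hence on the whole graph of $f$.

Finally, given any $c\in U$, choose admissible points $c_j\to c$. Then $f_{c_j}\to f_c$ smoothly on compact subsets of $\Delta^m\setminus I_c$. Lemma \ref{lemmavol} and Fatou's lemma give $\int_{\Delta^m\setminus I_c}(f_c^*\omega+\beta)^m\le V$, which bounds the volume of the graph.
\end{proof}

\section{Continuing the map}\label{sectcont}

In this section we prove Theorem \ref{thmmain}. We need two results of Ivashkovich, which hold for any Hermitian manifold $M$, compact or not. Part (a) below is the one-parameter case of \cite[Theorem 1.1]{I2}, and part (b) is \cite[Lemma 1.3]{I3}.

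\begin{theorem}[Ivashkovich]\label{thmiv}
Let $K'\subset M$ be compact.
\begin{enumerate}
\item[(a)] Let $f:\Delta\times A^m_r\to M$ be holomorphic with image in $K'$, and let $c_j\to c_\infty\in\Delta$ with $c_j\ne c_\infty$. Suppose that the maps $f(c_j,\cdot)$ extend meromorphically to $\Delta^m$, with images in $K'$ and graphs of uniformly bounded volume. Then $f$ extends meromorphically to $W\times\Delta^m$ for some neighborhood $W$ of $c_\infty$.
\item[(b)] Let $f$ be holomorphic near $\ov{\Delta^p}\times\ov{A^m_r}$, and map this set into $K'$. Suppose that for every $s\in\ov{\Delta^p}$ the map $f(s,\cdot)$ extends meromorphically to $\ov{\Delta^m}$, with image in $K'$ and graph of volume bounded independently of $s$. Then $f$ extends meromorphically to $\Delta^{p+m}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Meromorphic extensions to connected open sets are unique. It therefore suffices to extend $z\mapsto f(\lambda z)$ for each $\lambda<1$ close to $1$. After increasing $r$, we may thus assume that $f$ is holomorphic near the closure of $H^{p,m}$.

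Suppose first that $p=1$. Then there are $K$ and $\Lambda$ such that (\ref{hyp}) holds with $U=\Delta$. Let $t\in[\ve,1]$ be the largest number such that $f$ extends meromorphically to $\Delta_t\times\Delta^m$. Proposition \ref{propdiam} applies with $U=\Delta_t$.

Assume for a contradiction that $t<1$. Each $c_\infty\in\partial\Delta_t$ is a limit of points of $\Delta_t$. By Theorem \ref{thmiv}(a) with $K'=\{\rho\le R_*\}$, the map $f$ extends to $W\times\Delta^m$ for a disc $W$ centered at $c_\infty$. All of these extensions coincide with $f$ on $W\times A^m_r$. They therefore agree with one another on overlaps, and with the extension over $\Delta_t$. By compactness of $\partial\Delta_t$, this contradicts the maximality of $t$. Hence $t=1$, and the bounds of Proposition \ref{propdiam} hold for all $c\in\Delta$.

Now let $p$ be arbitrary. For $b\in\partial(\Delta^p)$, define $f^b(c,\zeta)=f(cb,\zeta)$ on $H^{1,m}$. These maps satisfy (\ref{hyp}) with $K$ and $\Lambda$ independent of $b$. Every $s\in\Delta^p$ has the form $cb$ with $c\in\Delta$. By the case $p=1$, every $f(s,\cdot)$ extends meromorphically to $\Delta^m$, with image in one fixed compact set and graph of uniformly bounded volume. Applying Theorem \ref{thmiv}(b) over each smaller closed polydisc in $\Delta^p$ completes the proof.
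\end{proof}

\begin{remark}
If $f$ has rank at most $m$ everywhere, then $\det g\equiv0$ and Lemma \ref{lemmadet} is trivial. For such maps, Theorem \ref{thmmain} holds for every complete K\"ahler manifold.
\end{remark}

\section{Domains of holomorphy and K\"ahler surfaces}\label{sectsurf}

We turn to Theorem \ref{thmsurf}. The first step is to allow meromorphic maps in Theorem \ref{thmmain} when $m=1$.

\begin{lemma}\label{lemmamero}
If $M$ is a complete K\"ahler manifold with $\Ric_2\le0$, then every meromorphic map $f$ from $H^{p,1}$ to $M$ extends meromorphically to $\Delta^{p+1}$.
\end{lemma}

\begin{proof}
We first note the following consequence of Theorem \ref{thmmain}.

\smallskip
\noindent $(*)$ \ \emph{Let $B\subset\C^p$ be a polydisc, $D'$ a disc, and $A'$ a concentric annulus with the same outer boundary. If a holomorphic map $B\times A'\to M$ extends meromorphically to $B_0\times D'$ for some nonempty open $B_0\subset B$, then it extends meromorphically to $B\times D'$.}
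\smallskip

Indeed, the indeterminacy set over $B_0$ is proper over $B_0$ and has dimension at most $p-1$. So the extension is holomorphic over a smaller open set, and an automorphism of $B$ produces a Hartogs figure.

Let $I$ be the indeterminacy set of $f$ in $\Delta^p\times A^1_r$. The set $P=\{s\in\Delta^p\mid\{s\}\times A^1_r\subset I\}$ is analytic of codimension at least two. Let $W$ be the open set of points of $\Delta^p$ having a neighborhood $B$ such that $f$ extends from $B\times A^1_r$ to $B\times\Delta$. It is not empty. If $s\notin P$, then some circle $\{s\}\times\{|\zeta|=r'\}$ with $r<r'<1$ misses $I$. So $f$ is holomorphic on $B\times A'$ for a polydisc $B\ni s$ and a thin annulus $A'$. By $(*)$, if $B$ meets $W$ then $B\subset W$. As $\Delta^p\setminus P$ is connected, it is contained in $W$.

It remains to extend $f$ across $Q=P\times\Delta$, which has codimension at least two. Given $x\in Q$, take the complex line through $x$ and a nearby point outside $Q$ at which $f$ is holomorphic. Near $x$, this line meets $Q$ and the indeterminacy set of $f$ in at most countably many points. So it contains a small circle about $x$ near which $f$ is holomorphic. Choose affine coordinates in which the line is a slice, and take $B\times A'$ to be a small neighborhood of the circle. Then $Q\cap(B\times D')$ is proper over $B$ and has dimension at most $p-1$, so it misses $B_0\times D'$ for some nonempty open $B_0\subset B$. By $(*)$, $f$ extends near $x$.
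\end{proof}

We will use the solution of the Levi problem by Oka and Docquier-Grauert \cite{DG} in the following form. Let $\pi:Y\to X$ be an unramified domain over a Stein manifold of dimension $N\ge2$. Consider the holomorphic maps $\phi:H^{N-1,1}\to Y$ such that $\pi\circ\phi$ extends to a biholomorphism $\Phi$ from $\Delta^N$ onto an open subset of $X$. If every such $\phi$ extends holomorphically to $\Delta^N$, then $Y$ is Stein.

\begin{proof}[Proof of Theorem \ref{thmsurf}]
For (i), let $f$ be a meromorphic map from $D\subset X$ to $M$, where $X$ is Stein of dimension $N\ge2$ (there is nothing to prove if $N=1$). In the space of germs of meromorphic maps from $X$ to $M$, let $Y$ be the component containing the germs of $f$. It is an unramified domain over $X$ containing $D$, and $f$ extends to a meromorphic map $\tilde f$ on $Y$.

Given $\phi$ and $\Phi$ as above, Lemma \ref{lemmamero} extends $\tilde f\circ\phi$ to a meromorphic map $h$ on $\Delta^N$. The germs of $h\circ\Phi^{-1}$ then define an extension of $\phi$. Hence $Y$ is Stein. It follows that the inclusion $D\to Y$ extends to a holomorphic map over $X$ from the envelope of holomorphy of $D$ to $Y$. Composing with $\tilde f$ proves (i).

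For (ii), a Stein manifold embeds properly in some $\C^N$, and the induced metric is complete with $\Ric\le0$ by the Gauss equation. Conversely, let $\pi:Y\to X$ be an unramified domain over a Stein surface, and suppose that $Y$ has a complete K\"ahler metric with $\Ric\le0$. Let $\phi$ and $\Phi$ be as above. By Theorem \ref{thmmain}, $\phi$ has a meromorphic extension, with graph $\Gamma\subset\Delta^2\times Y$.

By the identity principle, $\pi(y)=\Phi(z)$ for all $(z,y)\in\Gamma$. Each fiber of $\Gamma\to\Delta^2$ is thus compact and discrete, hence finite. A finite modification of a manifold is an isomorphism, so the extension is holomorphic. Therefore $Y$ is Stein.

For (iii), let $\Omega$ be the domain and let $B$ be a coordinate ball in the ambient surface. We apply the criterion to a component $Y$ of $\Omega\cap B$, with $X=B$. The same argument, with $\Omega$ as the target, shows that $\Phi(\Delta^2)\subset\Omega$. Hence $\Phi(\Delta^2)\subset Y$, and $Y$ is Stein.
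\end{proof}

\begin{remark}
Neither the K\"ahler condition nor the upper bound zero can be relaxed. Put $t=\log|z|^2$ on $\C^2\setminus\{0\}$. The Hermitian metric $\dd{t}{t}+|z|^4\,\ddbar t$ is complete and has determinant $1$, so its Chern-Ricci form vanishes.

On the punctured unit ball, the K\"ahler metric $\omega=\ddbar(t-\log(-t))$ is complete, with determinant $|z|^{-4}(1-1/t)\,t^{-2}$. Hence $\Ric(\omega)\le2\,\ddbar t\le2\omega$. After scaling, $\Ric(\omega)\le\ve\omega$ for any given $\ve>0$.
\end{remark}

\section{Examples in higher dimensions}\label{sectex}

Finally, we prove Theorem \ref{thmex}. Let $k=n-1\ge2$, use coordinates $(z,w)\in\C^k\times\C$, and write $\ofs=\ddbar\log|z|^2$. Both of our domains $\Omega$ will satisfy, for some $\ve>0$,
\begin{equation}\label{axis}
\{0<|z|<\ve,\ |w|<1\}\subset\Omega\subset\{z\ne0\}.
\end{equation}
Such a domain is not pseudoconvex, since holomorphic functions extend across a set of codimension $k\ge2$. Moreover, let $1\le m\le n-2$, and define a map by $z=\ve'(c-\frac12,\zeta,0,\dots,0)$ and $w=0$, with $\ve'$ small. It sends a figure $H^{1,m}$ into $\Omega$. Its extension to $\Delta^{1+m}$ meets $\{z=0\}$, so it has no meromorphic extension with values in $\Omega$. This gives the last assertion of the theorem.

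For part (i) we apply twice the following case of Calabi's construction \cite{C}.

\begin{lemma}\label{lemmacalabi}
Let $(B,\theta)$ be a complete K\"ahler manifold of dimension $d$ with $\Ric(\theta)=\kappa\theta$. Let $L\to B$ be a Hermitian line bundle such that $\tau=\log|\cdot|^2$ satisfies $\ddbar\tau=\theta$ away from the zero section.
\begin{enumerate}
\item[(i)] If $\kappa<1$, the disc bundle $\{|\cdot|<1\}$ has a complete K\"ahler metric with $\Ric(\omega)=-\omega$ of the form $\omega=(1-\kappa)\theta+\ddbar\, G(|\cdot|^2)$, with $G$ smooth on $[0,1)$.
\item[(ii)] If $\kappa<0$, the punctured disc bundle $\{0<|\cdot|<1\}$ has a complete K\"ahler metric with $\Ric(\omega)=-\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0=1-\kappa$ in case (i) and $x_0=-\kappa$ in case (ii), so that $x_0>0$. For $x>x_0$ define
$$\varphi(x)=x^{-d}\int_{x_0}^xy^d(y+\kappa)\,dy>0.$$
Then $\varphi(x_0)=0$, $\varphi'(x_0)=x_0+\kappa$, and $\varphi\sim x^2/(d+2)$ at infinity. The relation $\tau=-\int_x^\infty dy/\varphi(y)$ therefore defines $x$ as an increasing function of $\tau\in(-\infty,0)$. Choose $u(\tau)$ with $du/d\tau=x$, and set
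$$\omega=\ddbar u=x\,\theta+\varphi\,\dd{\tau}{\tau}=x\,\theta+\varphi^{-1}\dd{x}{x}.$$
We have $\Ric(\omega)=\kappa\theta-\ddbar\log(x^d\varphi)$. Since $\frac d{d\tau}\log(x^d\varphi)=x+\kappa$, this gives $\Ric(\omega)=-\omega$.

In case (i), $\varphi'(x_0)=1$, so $e^\tau$ is an analytic function of $x$ with a simple zero at $x_0$. Hence $u=x_0\tau+G(e^\tau)$ with $G$ smooth and $G'(0)>0$, and $\omega$ extends as a metric across the zero section. In case (ii), $\varphi$ has a double zero at $x_0$, so $\int dx/\sqrt\varphi$ diverges there. In both cases this integral diverges at infinity, and $\omega\ge x_0\theta$. Completeness follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmex}]
For (i), apply Lemma \ref{lemmacalabi}(i) with $B=\mathbb P^{k-1}$, $L=\mathcal O(-n)$, $\theta=n\,\ofs$ and $\kappa=k/n$. Since $(1-\kappa)n=1$, the disc bundle $D\subset\mathcal O(-n)$ has a complete K\"ahler-Einstein metric
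$$\omega_D=\ofs+\ddbar\, G(|\cdot|^2).$$
Next apply Lemma \ref{lemmacalabi}(ii) with $(B,\theta)=(D,\omega_D)$ and $\kappa=-1$. For $L$ we take the pullback of $\mathcal O(-1)$ to $D$, with its standard metric multiplied by $e^G$.

A nonzero vector of this bundle is a pair $(z,\xi)$, where $z\in\C^k\setminus\{0\}$ and $\xi\in D$ lies over $[z]$. We can write $\xi=w\,z^{\otimes n}$ for a unique $w\in\C$. In the coordinates $(z,w)$, the punctured disc bundle is the domain
\begin{equation}
\Omega=\left\{(z,w)\ \Big|\ z\ne0,\ \ |w|^2|z|^{2n}<1,\ \ |z|^2e^{G(|w|^2|z|^{2n})}<1\right\}\subset\C^n.
\end{equation}
It has a complete metric with $\Ric(\omega)=-\omega$ and satisfies (\ref{axis}). This proves (i).

For (ii), let $\Omega=\{0<|z|<1,\ |w|<1\}$. Put $t=\log|z|^2$ and $h=(1-|w|^2)^{-1}$, and define
$$u=-\log(-t)+e^{kt}h,\qquad\omega=\ddbar u.$$
Both terms of $u$ are plurisubharmonic. We have $h_{w\ov w}=(1+|w|^2)h^3$ and $h\,h_{w\ov w}-|h_w|^2=h^4$. The determinant of the complex Hessian of $u$ is therefore
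\begin{equation}\label{detex}
|z|^{-2k}\,u_t^{k-1}\left(u_{tt}u_{w\ov w}-|u_{t\ov w}|^2\right)=\left(\frac1{-t}+ke^{kt}h\right)^{k-1}\left(\frac{(1+|w|^2)h^3}{t^2}+k^2e^{kt}h^4\right).
\end{equation}
This is positive, so $\omega$ is K\"ahler. The functions $1/(-t)$, $e^t$, $h$ and $1+|w|^2$ have plurisubharmonic logarithms, a property preserved by sums and products. Hence the logarithm of (\ref{detex}) is plurisubharmonic, and $\Ric(\omega)\le0$.

For completeness, observe that
$$\omega\ge t^{-2}\,\dd{t}{t}+e^{kt}h^3\sqrt{-1}\,dw\wedge d\ov w.$$
Along a curve of finite length, the first term keeps $t$ in a compact subset of $(-\infty,0)$. The second then keeps $w$ in a compact subset of $\Delta$. So $\omega$ is complete, and Theorem \ref{thmex} is proved.
\end{proof}

\end{document}
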